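\documentclass{article}

\usepackage{amssymb,amsthm,amsmath}

\renewcommand{\subsection}[1]{\par\medskip\noindent\refstepcounter{subsection}{\bf (\arabic{section}\alph{subsection}) #1.}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Ext}{\mathit{Ext}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Smooth complete toric varieties without\\ full exceptional collections, via $\C^*$-equivariance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct smooth complete toric varieties, in every dimension $\geq 3$, whose derived categories have no full exceptional collection. Hence, projectivity cannot be removed from Kawamata's theorem. The argument makes exceptional objects equivariant for a $\C^*$-action, and uses the weights to turn the Euler form into a symmetric one. In our examples that form is indefinite, and its signature bounds the length of every exceptional collection.
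\end{abstract}

\section{Introduction}

\subsection{Exceptional collections}
Let $X$ be a smooth complete variety over $\C$, and $D^b(X)$ its bounded derived category of coherent sheaves. An exceptional collection is a sequence of objects $E_1,\dots,E_r$ such that
\begin{equation} \label{eq:exceptional}
\Ext^*(E_i,E_i) = \C \cdot \mathit{id}, \qquad \Ext^*(E_j,E_i) = 0 \;\text{ for } j>i.
\end{equation}
It is full if it generates $D^b(X)$, in which case $r = \rk K_0(X)$. We write $\ell(X)$ for the greatest length of an exceptional collection on $X$.

King \cite{king} conjectured that every smooth complete toric variety has a full strong exceptional collection of line bundles. Hille-Perling \cite{hille-perling} disproved that. Efimov \cite{efimov} went further, finding for each $c>3/4$ toric Fano varieties on which exceptional collections of line bundles have length less than $c \cdot \rk K_0(X)$. These counterexamples depend on the restriction to line bundles, as one sees from the smooth case of \cite[Theorem 1.1]{kawamata}:

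\begin{theorem}[Kawamata] \label{th:kawamata}
Every smooth projective toric variety has a full exceptional collection.
\end{theorem}

This leaves the weakest form of King's conjecture, which asks for a full exceptional collection of arbitrary complexes on an arbitrary smooth {\em complete} toric variety. Theorem \ref{th:kawamata} is sometimes quoted in that generality (for instance in \cite{cdm,dlm}), but its proof follows the minimal model program and uses projectivity. It does cover dimension $\leq 2$, as well as Picard number $\leq 3$ \cite{kleinschmidt-sturmfels}, because projectivity is automatic there. To our knowledge, the general question has remained open. The answer is negative:

\begin{theorem} \label{th:main}
There is a smooth complete toric threefold $X$ with $K_0(X) \cong \Z^{24}$ and $\ell(X) \leq 20$. In particular, $X$ has no full exceptional collection.
\end{theorem}

The same happens in all higher dimensions, and the missing objects can account for a definite proportion of the Grothendieck group:

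\begin{theorem} \label{th:family}
For each odd $m \geq 3$ there is a smooth complete toric threefold $X_m$, such that the following holds.
\begin{itemize}
\item[(i)] For all $n \geq 3$, the $n$-fold $X = X_m \times (\PP^1)^{n-3}$ satisfies
\[
\rk K_0(X) = 2^{n-3}(2m^2+6), \qquad \ell(X) \leq 2^{n-4}(3m^2+13).
\]
\item[(ii)] For all $k \geq 1$, the power $X = (X_3)^k$ satisfies
\[
\rk K_0(X) = 24^k, \qquad \ell(X) \leq \tfrac12(24^k + 16^k).
\]
\end{itemize}
All these varieties are paved by affine spaces.
\end{theorem}

So $\ell(X)/\rk K_0(X)$ can be made smaller than any $c>3/4$ in each dimension $\geq 3$, and smaller than any $c > 1/2$ if the dimension is allowed to grow.

\begin{example} \label{th:example}
The threefold in Theorem \ref{th:main} is $X_3$. It has Picard number $11$. The rays of its fan are generated by the ten integer vectors $(x,y,1)$ with $x,y \geq 0$, $x+y \leq 3$, together with
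\[
(-2,-1,-1), \quad (0,-2,-1), \quad (-1,0,-1), \quad (-1,-1,-1).
\]
These lie on the boundary of a non-convex twisted prism, of the kind introduced by Sch\"onhardt \cite{schonhardt}. The maximal cones are described in Section \ref{sec:prisms}.
\end{example}

There are consequences for birational geometry. Bernardara-Bolognesi \cite{bb} asked whether every rational smooth projective variety is categorically representable in codimension two. For a threefold, this means having a semiorthogonal decomposition into pieces that come from curves. The analogous statement for complete varieties is false:

\begin{corollary} \label{th:representable}
The rational threefolds $X_m$ have no semiorthogonal decomposition all of whose components are equivalent to admissible subcategories of derived categories of smooth projective curves.
\end{corollary}

\begin{corollary} \label{th:blowdown}
There is a smooth complete toric threefold which has no full exceptional collection, but acquires one when a single smooth rational curve is blown up. There is also a smooth projective toric threefold carrying an exceptional collection which is not part of any full one.
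\end{corollary}

Collections that cannot be completed were known before on other varieties, starting with an example of Bondal and Kuznetsov \cite{kuznetsov}. Our results do not settle the question from \cite{bb} for projective varieties. They also do not decide whether $X_m$ has a tilting object, or whether the bounds above are attained.

\subsection{Changing parity}
The strategy comes from Seidel's work on Lagrangian spheres in $(A_m)$ Milnor fibres \cite{seidel}. There, an object which is rigid and simple is shown to be equivariant for a $\C^*$-action. The weights provide a second grading, and mixing it with the first one moves the problem from odd dimension, where the Euler form is skew, to even dimension, where it is symmetric and much more restrictive.

Exceptional objects are rigid and simple, so the same can be done on a variety $X$ with a $\C^*$-action. Let $\iota$ be the involution given by $-1 \in \C^*$. If $E$ and $F$ are equivariant, and one adds the weight to the cohomological degree, the Euler characteristic of $\Ext^*(E,F)$ becomes
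\begin{equation} \label{eq:twisted}
\chi_\iota(E,F) = \sum_i (-1)^i\, \mathrm{Tr}\big(\iota \,|\, \Ext^i(E,F)\big).
\end{equation}
This form only depends on what happens along the fixed locus $X^\iota$. It can therefore be symmetric even though $X$ is far from Calabi-Yau, and that leads to a general obstruction. In the statement, dimensions are complex, and $\sign(Z)$ is the topological signature (equal to $1$ for a point).

\begin{theorem} \label{th:signature}
Let $X$ be a smooth complete variety with a $\C^*$-action. Suppose that every connected component $Z \subset X^\iota$ has even dimension, and that $c_1(X)|Z$ vanishes in $H^2(Z;\R)$. Set
\begin{equation} \label{eq:b-sigma}
b = \sum_Z \dim H^{\mathit{even}}(Z;\R), \qquad \sigma = \sum_Z (-1)^{\dim(Z)/2} \sign(Z).
\end{equation}
Then $\ell(X) \leq \frac12(b+\sigma)$.
\end{theorem}

The closest earlier work is by Polishchuk \cite{polishchuk}. He proved equivariance for exceptional objects on projective varieties, a result which we will use and which was also the model for \cite{seidel}. He further observed that the equivariant Euler form can become Hermitian at a finite order element with isolated fixed points, and that exceptional collections are then orthonormal \cite[Theorem 1.1]{polishchuk}. His applications are to cases where the form is positive definite, and yield congruences for the classes of exceptional objects. Theorem \ref{th:signature} extends his observation to fixed components of positive dimension, which force the form to be indefinite. The main new ingredient is the construction of complete fans for which such components exist.

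\section{Geometric background}

\subsection{Toric varieties}
We need a few standard facts, for which \cite{cls} is a reference. Let $X$ be a smooth complete toric variety, and $e(X)$ the number of maximal cones in its fan, or equivalently the number of torus fixed points. The cohomology of $X$ lies in even degrees and has total dimension $e(X)$, and $H^{>0}(X,\OO_X) = 0$. The canonical divisor is $-\sum_v D_v$, where $v$ runs over the primitive generators of the rays. If $Z$ is a smooth complete toric surface, then
\begin{equation} \label{eq:surface}
\int_Z c_1(Z)^2 = 12-e(Z), \qquad \sign(Z) = \frac13 \int_Z p_1(Z) = 4-e(Z).
\end{equation}
Our fans will be produced by the following familiar criterion.

\begin{lemma} \label{th:fan}
Let $S$ be an oriented triangulated two-sphere, with vertices labeled by vectors in $\Z^3$. Suppose that the labels of each positively oriented triangle have determinant $1$. Suppose also that some point of $\R^3$ lies in the interior of the cone spanned by one triangle, and in none of the cones spanned by the others. Then these cones and their faces form a smooth complete fan.
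\end{lemma}

\begin{proof}
Extend the labeling linearly over each triangle and project radially, to get a map $f: S \rightarrow S^2$. On each triangle, $f$ is an orientation-preserving embedding. Hence it is a local homeomorphism away from the vertices, and near a vertex it is topologically equivalent to $z \mapsto z^d$ for some $d \geq 1$. In other words, $f$ is a branched covering. By the second assumption its degree is $1$, so it is a homeomorphism. This says that the cones cover $\R^3$ and meet along common faces. Smoothness is the condition on determinants.
\end{proof}

\begin{lemma} \label{th:paving}
Let $X$ be a product of smooth complete toric threefolds and projective lines. Then $X$ is paved by $e(X)$ affine spaces, and $K_0(X) \cong \Z^{e(X)}$.
\end{lemma}

\begin{proof}
Pavings pass to products, so for the first claim we may consider a single threefold. Its fan is a triangulated two-sphere, hence shellable by the theorems of Steinitz and Bruggesser-Mani \cite{ziegler}. Order the affine charts $U_1,U_2,\dots$ according to a shelling. Among the faces of the $i$-th maximal cone which belong to no earlier one, there is a unique minimal face. Therefore, $U_i \setminus (U_1 \cup \dots \cup U_{i-1})$ is a coordinate subspace of $U_i \cong \C^3$. This gives the paving.

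By the localization sequence, the structure sheaves of the closures of the cells generate $K_0(X)$. They are independent, because their Chern characters form a basis of rational cohomology.
\end{proof}

\subsection{The Lefschetz formula}
Let $X$ be a smooth complete variety with an involution $\iota$, and $Z$ a component of $X^\iota$. Write $x_i$ for the Chern roots of its tangent bundle, and $y_j$ for those of its normal bundle. Define
\begin{equation} \label{eq:tau}
\begin{aligned}
\tau_Z & = \prod_i \frac{x_i}{1-e^{-x_i}} \prod_j \frac{1}{1+e^{-y_j}} \\
& = \exp\big(\tfrac12 c_1(X)|Z\big) \prod_i \frac{x_i/2}{\sinh(x_i/2)} \prod_j \frac{1}{2\cosh(y_j/2)}.
\end{aligned}
\end{equation}
An $\iota$-equivariant vector bundle $V$ splits over $X^\iota$ into eigenbundles $V_+ \oplus V_-$, and we set
\begin{equation}
\mathit{ch}_\iota(V) = \mathit{ch}(V_+) - \mathit{ch}(V_-) \in H^{\mathit{even}}(X^\iota;\R).
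\end{equation}
The holomorphic Lefschetz theorem \cite[Theorem 4.6]{atiyah-singer} states that
\begin{equation} \label{eq:lefschetz}
\sum_i (-1)^i\, \mathrm{Tr}\big(\iota \,|\, H^i(X,V)\big) = \sum_Z \int_Z \mathit{ch}_\iota(V)\, \tau_Z.
\end{equation}
It holds on any compact complex manifold, without a K\"ahler assumption, and hence applies to our $X$ by GAGA for complete varieties.

\section{Twisted prisms\label{sec:prisms}}

\subsection{Definition of the fan}
Fix an odd integer $m \geq 3$. Indices $i$ are taken mod $3$. Consider the following points of $\Z^2$:
\begin{equation}
\begin{aligned}
& A_1 = (0,0), && A_2 = (m,0), && A_3 = (0,m), \\
& B_1 = (1-m,-1), && B_2 = (0,1-m), && B_3 = (-1,0).
\end{aligned}
\end{equation}
Let $\Delta_+$ and $\Delta_-$ be the triangles with vertices $A_i$ and $B_i$, respectively. The sides of $\Delta_-$ are the primitive vectors
\[
B_2 - B_1 = (m-1,2-m), \quad B_3 - B_2 = (-1,m-1), \quad B_1 - B_3 = (2-m,-1).
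\]
In both triangles the vertices are listed anticlockwise, and their doubled areas are $m^2$ and $m^2-3m+3$. Choose triangulations of $\Delta_+$ and $\Delta_-$ which use all lattice points as vertices. Any choice will do. By Pick's theorem, all the small triangles have area $1/2$.

It is convenient to introduce the auxiliary vectors
\begin{equation}
u_1 = (-1,0), \quad u_2 = (1,-1), \quad u_3 = (0,1).
\end{equation}
They satisfy $u_1+u_2+u_3 = 0$ and $\det(u_i,u_{i+1}) = 1$, so they span the fan of $\PP^2$. Direct substitution shows that
\begin{equation} \label{eq:identities}
A_{i+1} = A_i - m u_i, \qquad A_i + B_i = u_{i+1} + m u_i.
\end{equation}
In particular, the lattice points on the side $[A_i,A_{i+1}]$ are $A_{i,j} = A_i - j u_i$, for $0 \leq j \leq m$.

For $P \in \Z^2$, write $P^\pm = (P,\pm 1) \in \Z^3$. We take the following oriented triangles:
\begin{itemize}
\item[(a)] $(P^+,Q^+,R^+)$, where $PQR$ is a small triangle of $\Delta_+$, ordered anticlockwise;
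\item[(b)] $(P^-,Q^-,R^-)$, where $PQR$ is a small triangle of $\Delta_-$, ordered clockwise;
\item[(c)] $(A_{i,j+1}^+,A_{i,j}^+,B_i^-)$, for all $i$ and $0 \leq j < m$;
\item[(d)] $(B_i^-,B_{i+1}^-,A_{i+1}^+)$, for all $i$.
\end{itemize}
Together they form an oriented triangulated two-sphere. Indeed, they subdivide the combinatorial octahedron whose oriented faces are $A_1A_2A_3$, $B_3B_2B_1$, $A_{i+1}A_iB_i$ and $B_iB_{i+1}A_{i+1}$.

\begin{lemma} \label{th:complete}
The cones over the triangles (a)--(d) define a smooth complete toric threefold $X_m$, with $e(X_m) = 2m^2+6$.
\end{lemma}

\begin{proof}
Set
\begin{equation} \label{eq:w}
w_{i,j} = A_{i,j} + B_i = u_{i+1} + (m-j)u_i \qquad (0 \leq j \leq m).
\end{equation}
From $\det(u_i,u_{i+1}) = 1$ one gets
\begin{equation} \label{eq:w-det}
\det(w_{i,j},w_{i,j+1}) = 1, \qquad \det(w_{i,m},w_{i+1,0}) = 1.
\end{equation}
The vectors $u_i = w_{i-1,m}, w_{i,0}, \dots, w_{i,m} = u_{i+1}$ subdivide the cone spanned by $u_i$ and $u_{i+1}$. Hence, the pairs appearing in \eqref{eq:w-det} span the maximal cones of a complete fan in $\R^2$.

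We now check the assumptions of Lemma \ref{th:fan}. Triangles of types (a) and (b) have determinant $1$, because of their area and our choice of orientation. For the other two types, add the third vector to the first two. This gives
\[
\begin{aligned}
& \det(A_{i,j+1}^+,A_{i,j}^+,B_i^-) = -\det(w_{i,j+1},w_{i,j}) = 1, \\
& \det(B_i^-,B_{i+1}^-,A_{i+1}^+) = \det(w_{i,m},w_{i+1,0}) = 1.
\end{aligned}
\]
Next, intersect all cones with the plane $\R^2 \times \{0\}$. Those of types (a) and (b) meet it only at the origin. Those of types (c) and (d) meet it in the maximal cones of the planar fan described above, each of which occurs once. The point
\[
(w_{1,0}+w_{1,1},0) = A_{1,0}^+ + A_{1,1}^+ + 2B_1^-
\]
is therefore interior to one of our cones, and lies in no other.

The number of triangles is $m^2 + (m^2-3m+3) + 3m + 3 = 2m^2+6$.
\end{proof}

\begin{remark}
In view of Theorem \ref{th:kawamata}, our results imply that $X_m$ is not projective. One can confirm this directly. The two maximal cones containing the wall spanned by $A_{i+1}^+$ and $B_i^-$ have third generators $A_{i,m-1}^+$ and $B_{i+1}^-$. By \eqref{eq:identities},
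\[
A_{i,m-1}^+ + B_{i+1}^- = (m-1)(A_{i+1}^+ + B_i^-).
\]
A strictly convex function $\phi$, linear on each cone, would therefore satisfy
\[
\begin{aligned}
\phi(A_{i,m-1}^+) + \phi(B_{i+1}^-) & > (m-1)\big(\phi(A_{i+1}^+) + \phi(B_i^-)\big), \\
m\,\phi(A_{i,m-1}^+) & \leq \phi(A_i^+) + (m-1)\phi(A_{i+1}^+).
\end{aligned}
\]
Summing over $i$ shows that $t = \sum_i \big(\phi(A_i^+) + \phi(B_i^-)\big)$ satisfies $t > (m-1)t$, so $t<0$. But the six vectors $A_i^+, B_i^-$ add up to zero, and convexity then gives $t \geq 0$.
\end{remark}

\subsection{The fixed locus}
Let $\C^*$ act on $X_m$ through the cocharacter $\lambda = (1,1,1) \in \Z^3$, so that $\iota$ is the element $(-1,-1,-1)$ of the torus.

\begin{lemma} \label{th:fixed}
Each component of $X_m^\iota$ is either a torus fixed point, or a toric divisor on which the canonical bundle of $X_m$ is trivial.
\end{lemma}

\begin{proof}
Take a maximal cone with generators $v_1,v_2,v_3$, and write $\lambda = \sum_k \lambda_k v_k$. On the corresponding chart $\C^3$, the involution multiplies the $k$-th coordinate by $(-1)^{\lambda_k}$. Since $\lambda$ and all the $v_k$ have last coordinate $\pm 1$, the sum $\lambda_1+\lambda_2+\lambda_3$ is odd. If all three $\lambda_k$ are odd, the origin is the only fixed point in this chart. Otherwise exactly one $\lambda_k$ is odd, which means that $v_k \equiv \lambda$ mod $2$, and the fixed locus in the chart is its intersection with $D_{v_k}$. Hence $X_m^\iota$ is the disjoint union of some torus fixed points, and of the divisors $D_v$ for those generators $v = P^\pm$ such that both coordinates of $P$ are odd.

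No such $P$ lies on the boundary of the relevant triangle $\Delta_\pm$. For $\Delta_+$, this is because the sides lie on the lines $x = 0$, $y = 0$ and $x+y = m$, with $m$ odd. The only boundary lattice points of $\Delta_-$ are the $B_i$, which reduce to $(0,1)$, $(0,0)$ and $(1,0)$ mod $2$.

It follows that the maximal cones containing $v$ are either all of type (a) or all of type (b). Their charts form a neighbourhood $U$ of $D_v$. All generators of these cones have the same last coordinate $\pm 1$. Therefore the sum of the toric divisors of $U$ is the divisor of a character, and the canonical bundle is trivial on $U$.
\end{proof}

\section{Proofs of the main theorems}

\subsection{Bounds on the length}
By Lemma \ref{th:fixed}, the $\C^*$-action on $X_m$ meets the requirements of Theorem \ref{th:signature}, whose proof is postponed to Section \ref{sec:equivariant}. It remains to compute the numbers \eqref{eq:b-sigma}.

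\begin{lemma} \label{th:numbers}
For $X_m$, one has $b = 2m^2+6$ and $\sigma = m^2+7$.
\end{lemma}

\begin{proof}
Suppose that the fixed locus consists of $p$ points and of toric surfaces $Z_1,\dots,Z_s$. It contains all torus fixed points of $X_m$, so
\begin{equation}
b = p + \sum_j e(Z_j) = e(X_m) = 2m^2+6.
\end{equation}
From \eqref{eq:surface} we get
\begin{equation} \label{eq:sigma}
\sigma = p + \sum_j \big(e(Z_j) - 4\big) = b - 4s.
\end{equation}
To determine $s$, apply \eqref{eq:lefschetz} to the structure sheaf, for which the left hand side is $1$. An isolated fixed point contributes $1/8$. For a fixed surface $Z$, the normal bundle has first Chern class $-c_1(Z)$. By \eqref{eq:tau} and \eqref{eq:surface}, the contribution is
\begin{equation}
\int_Z \frac12 \Big(1 - \frac{p_1(Z)}{24}\Big)\Big(1 - \frac{c_1(Z)^2}{8}\Big) = -\frac{(4-e(Z)) + (12-e(Z))}{16} = \frac{e(Z)}{8} - 1.
\end{equation}
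Adding up yields $1 = b/8 - s$, so $s = (m^2-1)/4$. Now insert this into \eqref{eq:sigma}.
\end{proof}

\begin{example}
Take $m = 3$, and triangulate $\Delta_+$ by lines parallel to its sides. The fixed surfaces correspond to the rays through $(1,1,1)$ and $(-1,-1,-1)$. They are a del Pezzo surface of degree six and a projective plane. That leaves $24-6-3 = 15$ isolated fixed points, and the Lefschetz formula reads $15/8 - 2/8 - 5/8 = 1$. We have $b = 24$ and $\sigma = 15 + 2 - 1 = 16$.
\end{example}

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:family}]
The statements about pavings and $K_0$ follow from Lemmas \ref{th:paving} and \ref{th:complete}. The hypotheses of Theorem \ref{th:signature} are preserved under taking products, with the diagonal $\C^*$-action. So long as the fixed loci have no odd cohomology, which is the case here, both $b$ and $\sigma$ are multiplicative. The standard action on $\PP^1$ satisfies the hypotheses, with $b = \sigma = 2$. Theorem \ref{th:signature} and Lemma \ref{th:numbers} now give
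\[
\ell\big(X_m \times (\PP^1)^{n-3}\big) \leq 2^{n-3} \cdot \frac{(2m^2+6) + (m^2+7)}{2}, \qquad
\ell\big((X_3)^k\big) \leq \frac{24^k+16^k}{2}.
\]
Theorem \ref{th:main} is the case $k = 1$.
\end{proof}

\subsection{Birational applications}
Both corollaries use only the non-existence of a full exceptional collection.

\begin{proof}[Proof of Corollary \ref{th:representable}]
Suppose that such a decomposition exists. The derived category of a connected curve $C$ of positive genus has no admissible subcategories other than zero and itself \cite{okawa}. It cannot occur as a component, since $K_0(C)$ contains $\mathit{Pic}^0(C)$, whereas $K_0(X_m)$ is finitely generated. A nonzero admissible subcategory of $D^b(\PP^1)$ is either the whole category or generated by one line bundle. Hence every component is generated by an exceptional collection, and so is $D^b(X_m)$. This contradicts Theorem \ref{th:family}.
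\end{proof}

\begin{proof}[Proof of Corollary \ref{th:blowdown}]
By the toric Chow lemma \cite{cls}, there is a birational toric morphism $X' \rightarrow X_3$ with $X'$ projective. De Concini-Procesi \cite{deconcini-procesi} show that the indeterminacy of a birational toric map, from a smooth toric variety to a complete one, can be removed by repeatedly blowing up orbit closures of codimension two. We get a sequence of blowups along smooth rational curves,
\[
Y = Y_r \longrightarrow Y_{r-1} \longrightarrow \cdots \longrightarrow Y_0 = X_3,
\]
whose composition factors through $X'$. Since $Y \rightarrow X_3$ is a projective morphism, so is $Y \rightarrow X'$. Hence $Y$ is projective, and has a full exceptional collection by Theorem \ref{th:kawamata}. Because $Y_0$ has none, one of the steps $Y_j \rightarrow Y_{j-1}$ proves the first claim.

Orlov's blowup formula \cite{orlov} provides a semiorthogonal decomposition $D^b(Y) = \langle E_1,\dots,E_{2r}, D^b(X_3) \rangle$, where the $E_j$ form an exceptional collection. Suppose that they were part of a full one. By mutating the remaining objects of that collection to the right of the $E_j$, we would obtain a full exceptional collection in $D^b(X_3)$, which is impossible.
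\end{proof}

\section{Equivariant exceptional objects\label{sec:equivariant}}

\subsection{Existence of lifts}
Throughout this section, $X$ is a smooth complete variety with an action of $\C^*$. By a lift of an object of $D^b(X)$, we mean an object of the bounded derived category of equivariant coherent sheaves which becomes isomorphic to the given one after forgetting the action. We rely on the following special case of \cite[Lemma 2.2]{polishchuk}.

\begin{theorem}[Polishchuk] \label{th:polishchuk}
On a smooth projective variety with a $\C^*$-action, every exceptional object has a lift.
\end{theorem}

\begin{lemma} \label{th:lift}
The same is true for any smooth complete $X$.
\end{lemma}

\begin{proof}
By the equivariant Chow lemma \cite{sumihiro} and functorial resolution of singularities \cite{kollar}, there is an equivariant birational morphism $\pi: Y \rightarrow X$ with $Y$ smooth and projective. (In the toric case, this is just a refinement of the fan.) Since $X$ is smooth, $R\pi_*\OO_Y \cong \OO_X$. Hence $R\pi_* L\pi^* \cong \mathit{id}$, and $L\pi^*$ is fully faithful. If $E$ is exceptional, so is $L\pi^*E$, which then has a lift $F$ by Theorem \ref{th:polishchuk}. Derived pushforward commutes with forgetting the action, so $R\pi_*F$ is a lift of $E$.
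\end{proof}

\subsection{The symmetric form}
For an even degree cohomology class $\alpha$, let $\alpha^\vee$ be the result of multiplying its component in $H^{2j}$ by $(-1)^j$. This operation is a ring automorphism. Equip $H = H^{\mathit{even}}(X^\iota;\R)$ with the bilinear form
\begin{equation} \label{eq:pairing}
\langle \alpha,\beta \rangle = \sum_Z \int_Z \alpha^\vee \beta\, \tau_Z.
\end{equation}

Since $X$ is smooth and separated, every coherent sheaf is a quotient of a vector bundle $V$. If the sheaf is $\iota$-equivariant, it is then an equivariant quotient of $V \oplus \iota^*V$. It follows that every bounded complex of $\iota$-equivariant coherent sheaves is quasi-isomorphic to a bounded complex of $\iota$-equivariant vector bundles. This extends $\mathit{ch}_\iota$ additively to all such complexes.

\begin{lemma} \label{th:riemann-roch}
For equivariant objects $E$ and $F$, we have $\chi_\iota(E,F) = \langle \mathit{ch}_\iota(E), \mathit{ch}_\iota(F) \rangle$.
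\end{lemma}

\begin{proof}
Both sides are additive in each variable, so we may assume that $E$ and $F$ are $\iota$-equivariant vector bundles. In that case $\mathit{ch}_\iota(E^* \otimes F) = \mathit{ch}_\iota(E)^\vee \mathit{ch}_\iota(F)$, and the claim is \eqref{eq:lefschetz} for $V = E^* \otimes F$.
\end{proof}

\begin{lemma} \label{th:symmetric}
Under the hypotheses of Theorem \ref{th:signature}, the form \eqref{eq:pairing} is symmetric and nondegenerate, of rank $b$ and signature $\sigma$.
\end{lemma}

\begin{proof}
Different components of $X^\iota$ give orthogonal summands, so consider a single component $Z$, of even dimension $d$. Because $c_1(X)|Z = 0$, the exponential factor in the second line of \eqref{eq:tau} equals $1$. The other factors are even functions of the Chern roots, so $\tau_Z^\vee = \tau_Z$. Because $d$ is even, $\alpha \mapsto \alpha^\vee$ is the identity in top degree. Therefore
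\[
\int_Z \alpha^\vee \beta\, \tau_Z = \int_Z (\alpha^\vee \beta\, \tau_Z)^\vee = \int_Z \beta^\vee \alpha\, \tau_Z,
\]
which proves symmetry. The class $\tau_Z$ has constant term $2^{-\mathrm{codim}(Z)}$, hence is invertible, and nondegeneracy follows from Poincar\'e duality.

Let $I \subset H^{\mathit{even}}(Z;\R)$ be the subspace of classes of degree $>d$. It is isotropic, and $I^\perp$ consists of the classes of degree $\geq d$. The signature is therefore equal to that of the induced form on $I^\perp/I = H^d(Z;\R)$. This is the intersection form multiplied by $(-1)^{d/2}\, 2^{-\mathrm{codim}(Z)}$, whose signature is $(-1)^{d/2}\sign(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:signature}]
Let $E_1,\dots,E_r$ be an exceptional collection. Choose lifts using Lemma \ref{th:lift}, and set $\alpha_i = \mathit{ch}_\iota(E_i) \in H$. The identity endomorphism of $E_i$ is $\iota$-invariant. Hence, \eqref{eq:exceptional} and Lemma \ref{th:riemann-roch} yield
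\[
\langle \alpha_i,\alpha_i \rangle = 1, \qquad \langle \alpha_j,\alpha_i \rangle = 0 \;\text{ for } j>i.
\]
By Lemma \ref{th:symmetric} the form is symmetric, so the $\alpha_i$ are orthonormal. They span a positive definite subspace of dimension $r$. A nondegenerate symmetric form of rank $b$ and signature $\sigma$ has no positive definite subspace of dimension greater than $\frac12(b+\sigma)$.
\end{proof}

\end{document}
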